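# Submodular function minimization on products of arbitrary finite lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a submodular function on a product of arbitrary finite lattices, given by a value oracle, can be minimized in strongly polynomial time. This answers a 2005 question of Cohen, Cooper, Jeavons and Krokhin. We extend the result to sublattices of products, and apply it to L-convex functions on tropical linear spaces. We also settle the companion question of Huber and Kolmogorov, in the negative: for every $k\ge3$, minimizing a $k$-submodular function requires exponentially many queries.

## 1. Introduction

A function $f$ on a lattice is *submodular* if
$$f(x)+f(y)\ge f(x\wedge y)+f(x\vee y)\quad\text{for all }x,y.$$

Hirai [H1] showed that the integer points of the tropical linear space of an integer-valued valuated matroid form a *uniform semimodular lattice*. These lattices generalize both $\mathbb Z^n$ and Euclidean buildings of type A. He also extended discrete convex analysis from $\mathbb Z^n$ to buildings of type A [H2], and to products of trees and buildings of type C [H3].

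The algorithmic theory on $\mathbb Z^n$ rests on polynomial-time minimization of submodular set functions. On products of uniform semimodular lattices, the corresponding local problem is submodular minimization on a product of geometric lattices. On products of trees, it is $k$-submodular minimization. We decide whether each of these problems is tractable in the value-oracle model.

### Previous results

Submodular functions on sublattices of $\{0,1\}^n$, and hence on distributive lattices, can be minimized in strongly polynomial time. This is due to Grötschel, Lovász and Schrijver [GLS], with combinatorial algorithms by Schrijver [S] and by Iwata, Fleischer and Fujishige [IFF]. The last paper asks for an extension to modular lattices.

Cohen, Cooper, Jeavons and Krokhin [CCJK] asked whether minimization on $L^n$ is oracle-polynomial for every fixed finite lattice $L$; see [Ku, §1]. The best partial answers I know are the following.

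- Krokhin and Larose [KL] showed that tractability is preserved by homomorphic images, direct products and Mal'tsev products. This covers the pentagon, but yields no new simple lattice.
- For diamonds (modular lattices of rank two), Kuivinen [Ku] gave a pseudo-polynomial algorithm. Fujishige, Király, Makino, Takazawa and Tanigawa [FKMTT] gave a polynomial one.
- If $f$ is given explicitly as a sum of submodular functions of bounded arity, linear programming works for every lattice [KTZ]. This does not apply to an oracle.

These results leave open, for example, the subspace lattice of the Fano plane.

For $k$-submodular functions, the case $k=2$ is oracle-polynomial [Q, FI]. Kolmogorov [Ko] extended this to strongly tree-submodular functions on binary trees. The cases of $k\ge 3$ and of non-binary trees are stated as open in [HK] and [KTZ, §1.4].

### New results

Throughout, $L_1,\dots,L_n$ are finite lattices given by their meet and join tables, and $N=\sum_i|L_i|$. The function to be minimized is rational-valued and given by a value oracle.

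**Theorem 1.** *A submodular function on $L_1\times\dots\times L_n$ can be minimized deterministically in strongly polynomial time. The number of oracle calls and arithmetic operations is $N^{O(1)}$, with an absolute exponent.*

Thus the lattices need not be fixed. Dependence on their sizes is unavoidable, even for $n=1$. On a diamond, give value $0$ to the top and bottom, $-1$ to one hidden atom, and $1$ to the other atoms. This function is submodular, and finding its minimizer takes $\Omega(N)$ queries.

A sublattice $K\subseteq\prod_iL_i$ is determined by its projections $K_{ij}\subseteq L_i\times L_j$, for $1\le i,j\le n$ [BP]. This generalizes the description of a ring family by a digraph.

**Theorem 2.** *Let $K\subseteq\prod_i L_i$ be a sublattice given by the projections $K_{ij}$, and let $q=\max_i|L_i|$. A submodular function on $K$ can be minimized with $N^{O(q)}$ oracle calls and arithmetic operations. If all $L_i$ are modular, $N^{O(1)}$ suffice.*

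**Theorem 3.** *Let $k\ge3$. Every randomized algorithm that finds a minimizer of a $k$-submodular function in $n$ variables with probability at least $2/3$ needs at least*
$$\frac23\left(\frac{k^2}{4(k-1)}\right)^{n/2}-1$$
*queries in the worst case. This holds even for functions with values in $\{-2,\dots,n\}$. The same query bound holds for strongly tree-submodular functions on any rooted tree having a vertex with $k$ children.*

Together with [Ko, Theorem 1], this shows that strongly tree-submodular minimization on a fixed rooted tree is oracle-polynomial if and only if the tree is binary.

**Method.** We run the ellipsoid method on the space of marginal distributions $\mu=(\mu_1,\dots,\mu_n)$. For each $\mu$ we construct a point $x$ and a separable function $h\le f$ whose mean under $\mu$ is at least $f(x)$. The main new ingredient, in Section 2, is a chain with decreasing slopes attached to any probability distribution on any finite lattice. It is modelled on the Harder–Narasimhan filtration, but needs neither modularity nor a rank function. For $L_i=\{0,1\}$, the construction reduces to Edmonds' greedy algorithm and the Lovász extension.

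## 2. The slope chain of a distribution

Fix a finite lattice $L$, with bottom $0$ and top $1$, and a random element $Y$ of $L$. For $u\le v$ put
$$\pi_{uv}(y)=(y\wedge v)\vee u\in[u,v].$$
For $u<v$, let $R(u,v)$ be the set of nondecreasing submodular functions $\rho$ on $[u,v]$ with $\rho(u)=0$ and $\rho(v)=1$. This polytope is nonempty, since it contains the indicator of $x\ne u$. Define the **slope**
$$\sigma(u,v)=\min_{\rho\in R(u,v)}\mathbb E\,\rho(\pi_{uv}Y)\in[0,1].$$
It is the value of a linear program with at most $|L|$ variables and $O(|L|^2)$ constraints.

For a function $g$ on $[0,v]$, put
$$D_g(u,v)=\mathbb E\,[\,g(Y\wedge v)-g(Y\wedge u)\,].$$
This is linear in $g$, and $D_g(u,v)=D_g(u,c)+D_g(c,v)$ whenever $u\le c\le v$. If $g$ is submodular, applying submodularity to $Y\wedge v$ and $u$ gives
$$D_g(u,v)\ge \mathbb E\,g(\pi_{uv}Y)-g(u).\tag{1}$$

We will use the following elementary fact.

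> **(F)** If $\alpha$ preserves binary joins and $\rho$ is nondecreasing and submodular, then $\rho\circ\alpha$ is nondecreasing and submodular.

It holds because $\alpha$ is monotone, so that $\alpha(x\wedge y)\le\alpha(x)\wedge\alpha(y)$.

In particular, each $\rho\in R(u,v)$ extends to a nondecreasing submodular function on $[0,v]$ by $x\mapsto\rho(x\vee u)$. We always use this extension. It satisfies
$$D_\rho(u,v)=\mathbb E\,\rho(\pi_{uv}Y).\tag{2}$$

**Lemma 4.** *Let $u\le c\le v$ with $u<v$. Let $g$ be submodular on $[0,v]$, and suppose that $c$ minimizes $g$ on $[c,v]$. Then*
$$D_g(c,v)\ge\sigma(u,v)\,(g(v)-g(c)).$$

*Proof.* For $x\in[u,v]$, define
$$\rho(x)=\min\{g(z):x\vee c\le z\le v\}-g(c).$$
This function is nondecreasing, with $\rho(u)=0$ and $\rho(v)=g(v)-g(c)$. It is submodular: if $z,z'$ attain the minima for $x,x'$, then $z\wedge z'$ and $z\vee z'$ are feasible for $x\wedge x'$ and $x\vee x'$. Thus $\rho$ is a nonnegative multiple of a member of $R(u,v)$.

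Since $\pi_{uv}(Y)\vee c=\pi_{cv}(Y)$, inequality (1) gives
$$D_g(c,v)\ge\mathbb E\,g(\pi_{cv}Y)-g(c)\ge\mathbb E\,\rho(\pi_{uv}Y)\ge\sigma(u,v)\rho(v).\qquad\square$$

As a consequence, for $u<w<v$,
$$\sigma(u,v)\ge\min\{\sigma(u,w),\sigma(w,v)\}.\tag{3}$$
Indeed, take $\rho\in R(u,v)$ attaining $\sigma(u,v)$. By (2) and two applications of Lemma 4,
$$\sigma(u,v)=D_\rho(u,w)+D_\rho(w,v)\ge\sigma(u,w)\rho(w)+\sigma(w,v)(1-\rho(w)).$$

Lemma 4 treats functions minimized at the bottom of an interval. The next lemma treats functions minimized at the top, and is the key step.

**Lemma 5.** *Let $u\le c$, and suppose that $\sigma(u,d)\le\lambda$ whenever $u<d\le c$. Let $g$ be submodular on $[0,c]$, and suppose that $c$ minimizes $g$ on $[u,c]$. Then*
$$D_g(u,c)\ge\lambda\,(g(c)-g(u)).$$

*Proof.* We use induction on $|[u,c]|$. The case $c=u$ is trivial.

Let $u<c$, and let $\rho\in R(u,c)$ attain $\sigma(u,c)$. Put
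$$\tau=\min\left\{\frac{g(x)-g(c)}{1-\rho(x)}:\ x\in[u,c],\ \rho(x)<1\right\}\ge0.$$
Let $d$ attain this minimum. Then $d<c$, because $\rho(c)=1$. The function $g'=g+\tau\rho$ is submodular on $[0,c]$, and
$$g'(x)-g'(c)=g(x)-g(c)-\tau(1-\rho(x))\ge0\qquad(x\in[u,c]),$$
with equality at $x=d$. So both $c$ and $d$ minimize $g'$ on $[u,c]$.

By (1), $D_{g'}(d,c)\ge0$. By induction,
$$D_{g'}(u,d)\ge\lambda(g'(d)-g'(u))=\lambda(g'(c)-g'(u)).$$
Adding these two inequalities and using (2), we obtain
$$D_g(u,c)+\tau\sigma(u,c)=D_{g'}(u,c)\ge\lambda(g(c)-g(u))+\tau\lambda.$$
Since $\sigma(u,c)\le\lambda$, the claim follows. $\square$

Call a pair $u<v$ **steepest** if $\sigma(u,d)\le\sigma(u,v)$ whenever $u<d\le v$.

**Proposition 6.** *If $u<v$ is steepest, then every submodular function $g$ on $[0,v]$ satisfies*
$$\mathbb E\,[\,g(Y\wedge v)-g(Y\wedge u)\,]\ge\sigma(u,v)\,(g(v)-g(u)).$$

*Proof.* Let $c$ minimize $g$ on $[u,v]$. Apply Lemma 5 on $[u,c]$ with $\lambda=\sigma(u,v)$, apply Lemma 4 on $[c,v]$, and add. $\square$

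We now construct the **slope chain** of $Y$. Start with $a_0=0$. Given $a_{j-1}<1$, let
$$\lambda_j=\max_{v>a_{j-1}}\sigma(a_{j-1},v),$$
and let $a_j$ be a maximal element among the maximizers. If there are several, take the first in a fixed listing of $L$.

Each pair $a_{j-1}<a_j$ is steepest. If $\lambda_{j+1}\ge\lambda_j$, then (3) gives $\sigma(a_{j-1},a_{j+1})\ge\lambda_j$, contradicting the choice of $a_j$. We therefore obtain
$$0=a_0<a_1<\dots<a_\ell=1,\qquad 1\ge\lambda_1>\dots>\lambda_\ell\ge0.$$
For a rational distribution, the chain and its slopes are computable in polynomial time by linear programming.

For example, if $L=\{0,1\}$, the only slope is $\Pr[Y=1]$. If $Y$ is uniform on the atoms of the five-element diamond, the chain is $0<1$, with slope $1/2$. In particular, the chain need not be maximal.

## 3. Proof of Theorem 1

Let $P=\prod_iL_i$, and let $f$ be submodular on $P$. Let $\Delta\subset\mathbb R^N$ be the set of tuples $\mu=(\mu_i)$, where $\mu_i$ is a probability distribution on $L_i$. Write $e(y)\in\Delta$ for the tuple of point masses at $y\in P$.

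We identify a separable function $h(y)=\sum_ih_i(y_i)$ with the vector $(h_i(a))_{i,a}$, absorbing constants into $h_1$. Thus $h(y)=h\cdot e(y)$.

A **cut at $\mu$** is a pair $(x,h)$, with $x$ in the domain of $f$ and $h$ separable, such that
$$h(y)\le f(y)\ \text{ for all $y$ in the domain of $f$},\qquad f(x)\le h\cdot\mu.\tag{4}$$

### 3.1 Greedy minorants

Consider a chain $0=x^0<x^1<\dots<x^m=1$ in $P$ in which step $t$ changes only one coordinate $i_t$, from $u_t$ to $v_t$. Let $g_t(a)$ be the value of $f$ at the point obtained from $x^t$ by setting coordinate $i_t$ to $a$. Then $g_t$ is submodular on $L_{i_t}$. Define the **greedy minorant** of the chain by
$$h(y)=f(0)+\sum_{t=1}^m\big[g_t(y_{i_t}\wedge v_t)-g_t(y_{i_t}\wedge u_t)\big].\tag{5}$$
It is separable and can be tabulated with $O(N^2)$ oracle calls.

We check that $h\le f$. Fix $y$ and $t$, and write $i=i_t$. Let $A=y\wedge x^t$, and let $B$ be $x^t$ with coordinate $i$ set to $y_i\wedge u_t$. Then $A\wedge B=y\wedge x^{t-1}$, while $A\vee B$ is $x^t$ with coordinate $i$ set to $y_i\wedge v_t$. Hence
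$$f(y\wedge x^t)-f(y\wedge x^{t-1})\ge g_t(y_i\wedge v_t)-g_t(y_i\wedge u_t).$$
Summing over $t$ gives $f(y)\ge h(y)$.

**Proposition 7.** *Given a rational $\mu\in\Delta$, a cut at $\mu$ can be computed with $O(N^2)$ oracle calls and a number of arithmetic operations polynomial in $N$ and the bit size of $\mu$.*

*Proof.* Compute the slope chain of each $\mu_i$. Sort all the steps of these $n$ chains by nonincreasing slope, breaking ties arbitrarily. This respects the order within each chain. Performing the steps in this order gives a chain $x^0<\dots<x^m$ as above, with slopes $\lambda_1\ge\dots\ge\lambda_m$.

Let $h$ be its greedy minorant, and put $\lambda_0=1$ and $\lambda_{m+1}=0$. Applying Proposition 6 to each $g_t$ gives
$$h\cdot\mu\ \ge\ f(0)+\sum_{t=1}^m\lambda_t\big(f(x^t)-f(x^{t-1})\big)
=\sum_{t=0}^m(\lambda_t-\lambda_{t+1})f(x^t).\tag{6}$$
The right side is a convex combination of the values $f(x^t)$. Take for $x$ the point $x^t$ of least value. $\square$

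### 3.2 From cuts to minimization

We use two standard results.

- **Ellipsoid method** [GLS, §6.4]. Given a strong separation oracle for a nonempty rational polyhedron in $\mathbb R^N$, and a bound $\varphi$ on its facet complexity, one can find a point of the polyhedron in oracle-polynomial time in $N$ and $\varphi$.
- **Frank–Tardos rounding** [FT]. Given $h\in\mathbb Q^N$ and a positive integer $M$, one can compute $\bar h\in\mathbb Z^N$ such that $\operatorname{sign}(\bar h\cdot b)=\operatorname{sign}(h\cdot b)$ for all $b\in\mathbb Z^N$ with $\|b\|_1<M$. The bit size of $\bar h$ and the number of arithmetic operations are polynomial in $N$ and $\log M$. Intermediate numbers have size polynomial in the input size.

**Lemma 8.** *Let $f$ be defined on a nonempty set $K\subseteq P$. Let $Q\subseteq\Delta$ be a polytope containing $e(K)$, with a polynomial-time separation algorithm. Suppose a cut at any rational $\mu\in Q$ can be computed with a number of oracle calls and operations polynomial in $N$ and the size of $\mu$. Then $f$ can be minimized with $N^{O(1)}$ oracle calls and operations.*

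*Proof.* Run the ellipsoid algorithm with a facet complexity bound $O(N)$ valid for every single $0/1$ point. Answer each query $\mu$ as follows.

- If $\mu\notin Q$, return a vector separating $\mu$ from $Q$.
- If $\mu\in Q$, compute a cut $(x,h)$ and record $x$. Let $p$ be the least common denominator of the entries of $\mu$. Round $h$ to $\bar h$ with $M=2np+1$. Return $\bar h$, or stop if $\bar h=0$.

The answers have size polynomial in $N$ and the size of the query, independently of $f$. The step bound guaranteed for the ellipsoid algorithm is therefore polynomial in $N$. We stop it if it exceeds that bound. If it outputs a point of $Q$, we compute one more cut there and record its $x$. Finally, we return the best recorded point.

Fix a minimizer $y^*$, and suppose that no recorded point is a minimizer. Then every computed cut satisfies
$$h\cdot e(y^*)\le f(y^*)<f(x)\le h\cdot\mu.\tag{7}$$
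The vector $p(e(y^*)-\mu)$ is integral and has $\ell_1$-norm less than $M$. Hence $\bar h\cdot e(y^*)<\bar h\cdot\mu$ as well.

All answers were therefore valid answers of a separation oracle for the polyhedron $\{e(y^*)\}$. So the algorithm outputs $e(y^*)$. The final cut, at $\mu=e(y^*)$, contradicts (7). $\square$

Theorem 1 follows from Proposition 7 and Lemma 8, with $Q=\Delta$. Outside the rounding procedure, values of $f$ are only compared or combined into the sums (5), so all numbers have polynomial size. $\blacksquare$

We also obtain an extension of Edmonds' min–max theorem to arbitrary lattices.

**Corollary 9.** *Let $B(f)$ be the convex hull of the greedy minorants of $f$. Then*
$$\min_{x\in P}f(x)=\max_{h\in B(f)}\ \sum_{i=1}^n\min_{a\in L_i}h_i(a).$$

*Proof.* The right side equals $\max_{h\in B(f)}\min_{\mu\in\Delta}h\cdot\mu$. This is at most $\min f$, because $h\le f$. By the minimax theorem it equals $\min_\mu\max_hh\cdot\mu$, which is at least $\min f$ by (6). $\square$

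## 4. Sublattices: proof of Theorem 2

Replace each $L_i$ by the projection of $K$, and discard one-element factors. If no factor remains, there is nothing to do.

For $a\in L_i$, let $\alpha_i(a)$ and $\gamma_i(a)$ be the least and greatest elements of $K$ with $i$th coordinate $a$. Their coordinates can be read from the sets $K_{ij}$.

The element $\alpha_i(a)$ is also the least element of $K$ with $i$th coordinate at least $a$. Consequently $\alpha_{ij}(a):=\alpha_i(a)_j$ preserves joins and $0$. Moreover, for $x\in\prod_iL_i$,
$$x\in K\iff\alpha_{ij}(x_i)\le x_j\ \text{ for all }i,j,\tag{8}$$
since the right side implies $x=\bigvee_i\alpha_i(x_i)$.

Let $Q$ consist of those $\mu\in\Delta$ for which every pair $\mu_i,\mu_j$ has a coupling supported on $K_{ij}$. This polytope contains $e(K)$, and linear programming gives a polynomial-time separation algorithm for it.

### 4.1 Slope chains are compatible with $K$

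For a slope chain $(a_j)$ and $\lambda\in\mathbb R$, write $a(\lambda)=a_j$, where $j$ is the number of its slopes that are at least $\lambda$. Write $a^i(\lambda)$ for this element in the slope chain of $\mu_i$.

**Lemma 10.** *If $\mu\in Q$, then $(a^1(\lambda),\dots,a^n(\lambda))\in K$ for every $\lambda$.*

*Proof.* First work in a single lattice. Call $c$ *heavy* if $c=0$ or $\sigma(0,c)\ge\lambda$. By (3), the element $a=a(\lambda)$ is heavy. We claim it is the greatest heavy element.

Suppose $c$ is heavy and $c\not\le a$. For $\rho\in R(a,a\vee c)$, the function $x\mapsto\rho(x\vee a)$ lies in $R(0,c)$ by (F). Also $(Y\wedge c)\vee a\le\pi_{a,a\vee c}(Y)$. Therefore
$$\sigma(a,a\vee c)\ge\sigma(0,c)\ge\lambda.$$
So the step of the chain leaving $a$ has slope at least $\lambda$, a contradiction.

Now fix $i,j$. Put $c=a^i(\lambda)$ and $c'=\alpha_{ij}(c)$. By (8), it suffices to show that $c'$ is heavy for $\mu_j$. We may assume $c'\ne0$, and hence $c\ne0$.

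Couple $Y_i\sim\mu_i$ and $Y_j\sim\mu_j$ on $K_{ij}$. Then $\alpha_{ij}(Y_i\wedge c)\le Y_j\wedge c'$. For $\rho\in R(0,c')$ we have $\rho\circ\alpha_{ij}\in R(0,c)$ by (F). Hence
$$\mathbb E\,\rho(Y_j\wedge c')\ge\mathbb E\,\rho(\alpha_{ij}(Y_i\wedge c))\ge\lambda.\qquad\square$$

### 4.2 Tight sublattices

Call $K$ **tight** if the two elements of each covering pair of $K$ differ in exactly one coordinate.

**Proposition 11.** *A submodular function $f$ on a tight sublattice can be minimized with $N^{O(1)}$ oracle calls and operations.*

*Proof.* By Lemma 8, it suffices to compute a cut at each rational $\mu\in Q$.

**Case 1: no two of the $n$ slope chains have a slope in common.** By Lemma 10, the merged chain $x^0<\dots<x^m$ of Proposition 7 lies in $K$. Define the separable function
$$h(y)=f(0)+\sum_{t=1}^m\big[f(\gamma_{i_t}(y_{i_t})\wedge x^t)-f(\gamma_{i_t}(y_{i_t})\wedge x^{t-1})\big].$$
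Fix $t$, and write $u=x^{t-1}$, $v=x^t$ and $i=i_t$.

For $y\in K$, put $\hat y=\gamma_i(y_i)\ge y$. The elements $y\wedge v$ and $\hat y\wedge u$ have meet $y\wedge u$. Their join is $\hat y\wedge v$, because $\hat y_i=y_i$ and $u_j=v_j$ for $j\ne i$. Thus
$$f(y\wedge v)-f(y\wedge u)\ge f(\hat y\wedge v)-f(\hat y\wedge u).$$
Summing over $t$ gives $h\le f$ on $K$.

Projection to coordinate $i$ maps the interval $[u,v]$ of $K$ isomorphically onto $[u_i,v_i]$. It is injective because the other coordinates are constant. It is surjective because we can apply $\pi_{uv}$ to any lift.

Let $Y_i\sim\mu_i$, and consider the random element $\hat Y=\gamma_i(Y_i)$ of $K$. For $u<d\le v$, the isomorphism sends $\pi_{ud}(\hat Y)$ to $\pi_{u_id_i}(Y_i)$. Hence $u<v$ is steepest in $K$ for $\hat Y$, with slope $\lambda_t$. Proposition 6, applied in $K$, gives
$$\mathbb E\,[f(\hat Y\wedge v)-f(\hat Y\wedge u)]\ge\lambda_t(f(v)-f(u)).$$
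So (6) holds, and $h$ together with the best $x^t$ is a cut.

**Case 2: general $\mu$.** We remove the ties by a perturbation. Compute a maximal chain $0=z^0<\dots<z^s=1$ of $K$. This takes polynomial time, because the upper covers of $z$ are the minimal elements among the $z\vee\alpha_i(a)$ with $a\not\le z_i$. Note that $s<N$. For $\varepsilon>0$, put
$$\mu^\varepsilon=\frac{\mu+\sum_{t=0}^s\varepsilon^{t+1}e(z^t)}{1+\sum_{t=0}^s\varepsilon^{t+1}}\in Q.$$

Let $\Phi_i$ be the finite set of functions $\rho\circ\pi_{uv}$ on $L_i$, where $u<v$ in $L_i$ and $\rho$ is a vertex of $R(u,v)$. Each $\phi\in\Phi_i$ has bit size $N^{O(1)}$, and satisfies $\phi(0)=0$ and $\phi(1)=1$.

Every slope for $\mu_i^\varepsilon$ is the minimum of $\phi\cdot\mu_i^\varepsilon$ over a fixed subset of $\Phi_i$. The slope chains and their merging order are therefore determined by the signs of the polynomials
$$(\phi\cdot\mu_i-\psi\cdot\mu_j)+\sum_{t=0}^s\varepsilon^{t+1}\big(\phi(z^t_i)-\psi(z^t_j)\big),\qquad\phi\in\Phi_i,\ \psi\in\Phi_j.\tag{9}$$

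If $i\ne j$, the polynomial (9) is nonzero. Indeed, $\phi(z_i^t)$ changes at some step of the chain, and by tightness $\psi(z_j^t)$ does not change at that step.

The polynomials (9) have degree at most $N$ and coefficients of polynomially bounded size. Cauchy's root bound gives an explicit rational $\varepsilon_0>0$ of polynomial size such that no nonzero one has a root in $(0,\varepsilon_0]$. This does not require listing the sets $\Phi_i$.

For all $\varepsilon\in(0,\varepsilon_0]$, Case 1 applies to $\mu^\varepsilon$ and yields the same chain, hence the same pair $(x,h)$. Compute this pair at $\varepsilon_0$. Letting $\varepsilon\to0$ in $f(x)\le h\cdot\mu^\varepsilon$ shows that it is a cut at $\mu$. $\square$

### 4.3 Reduction to the tight case

**Simple factors.** Suppose every $L_i$ is simple. Whenever two distinct coordinates determine each other, delete one of them. The kernels of the remaining projections are distinct maximal congruences of $K$. We claim that $K$ is now tight.

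Suppose a covering pair $u<v$ differs in two coordinates $i$ and $j$. The join of the two kernels is the full congruence. So there is a sequence in $K$ from $u$ to $v$ whose consecutive terms agree in coordinate $i$ or in coordinate $j$. Applying $\pi_{uv}$ gives such a sequence inside $\{u,v\}$, which is impossible. Thus Proposition 11 applies.

**Modular factors.** The congruence lattice of a finite modular lattice is Boolean, and its atoms are the congruences generated by covering pairs [G]. Hence $L_i$ has fewer than $|L_i|$ maximal congruences, and their intersection is trivial. They are computable in polynomial time, each being the join of all atoms but one.

Replace coordinate $i$ by all the corresponding simple quotients of $L_i$. This represents $K$ with simple factors of total size at most $N^2$. The new pair projections are images of the old ones. This proves the bound $N^{O(1)}$.

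**Arbitrary factors.** We use nested minimization, as in [KL]. By exhaustive search, find for each $i$ a surjective homomorphism $p_i:L_i\to S_i$ onto a simple lattice with at least two elements. Let $p=(p_i)$, and define
$$f'(w)=\min\{f(x):x\in K,\ p(x)=w\}\qquad(w\in p(K)).$$
This function is submodular, as one sees by taking the meet and join of minimizers in two fibres. By the simple case, it can be minimized with $N^{O(1)}$ evaluations.

To evaluate $f'(w)$, write $p_i^{-1}(w_i)=[b_i,c_i]$. The fibre over $w$ is the interval $[u,v]$ of $K$, where
$$u=\bigvee_i\alpha_i(b_i),\qquad v=\bigwedge_i\gamma_i(c_i).$$
Its pair projections are $K_{ij}\cap([u_i,v_i]\times[u_j,v_j])$, again by applying $\pi_{uv}$ to lifts. Its factors have at most $q-1$ elements each, so we can minimize over it recursively. The recursion has depth less than $q$, and the total cost is $N^{O(q)}$. $\blacksquare$

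## 5. The lower bound: proof of Theorem 3

Let $T$ be a tree with oriented edges and graph distance $d$. For vertices $a,b$ at distance $\ell$, take the vertices of the $a$–$b$ path at distances $\lfloor\ell/2\rfloor$ and $\lceil\ell/2\rceil$ from $a$. Name them $a\sqcap b$ and $a\sqcup b$ so that, if they differ, their edge points towards $a\sqcup b$.

Extend these operations coordinatewise to $T^n$. Call $f$ *tree-submodular* if
$$f(x)+f(y)\ge f(x\sqcap y)+f(x\sqcup y)\quad\text{for all }x,y.$$
When edges point away from a root, this is strong tree-submodularity [Ko]. For a star with $k$ leaves, rooted at its centre, it is $k$-submodularity [HK]. For the alternating orientation, it is L-convexity on a product of trees [H3, §2.1].

We prove the bound whenever some vertex $o$ has $k\ge3$ out-neighbours, which we name $1,\dots,k$. The argument uses the standard method of hiding a random solution, as in [FMV].

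For $z\in\{1,\dots,k\}^n$, define
$$s(x)=\sum_id(o,x_i),\qquad A_z(x)=\{i:\text{the path from $o$ to $x_i$ contains }z_i\}.$$
Put $\theta=\lfloor(n-1)/2\rfloor$ and $\phi(m)=\max(0,m-\theta)$. The hard function is
$$f_z(x)=s(x)-2\phi(|A_z(x)|).$$

**The function $f_z$ is tree-submodular.** Fix $x,y$. Let $C$ be the set of coordinates $i$ for which $o$ is an interior vertex of the $x_i$–$y_i$ path.

Distance from $o$ is convex along every path. For $i\in C$, let $p,p'\ge1$ be the distances of $x_i,y_i$ from $o$. The distances of the two midpoints from $o$ then sum to $|p-p'|\le p+p'-2$. Hence
$$s(x)+s(y)\ge s(x\sqcap y)+s(x\sqcup y)+2|C|.\tag{10}$$

Writing $A=A_z$, we have
$$A(x)\cap A(y)\subseteq A(x\sqcap y),\qquad (A(x)\cup A(y))\setminus C\subseteq A(x\sqcup y).$$
The first inclusion holds because each component of $T-o$ is a subtree. For the second, let $i\in A(x)\setminus C$. Then either $y_i$ lies in the same component as $x_i$, or $y_i=o$. In both cases $x_i\sqcup y_i$ lies in that component, since the edge $oz_i$ points towards $z_i$. The case $i\in A(y)\setminus C$ is symmetric.

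The function $\phi$ is convex, nondecreasing and $1$-Lipschitz. Therefore
$$\begin{aligned}
\phi(|A(x)|)+\phi(|A(y)|)&\le\phi(|A(x)\cap A(y)|)+\phi(|A(x)\cup A(y)|)\\
&\le\phi(|A(x\sqcap y)|)+\phi(|A(x\sqcup y)|)+|C|.
\end{aligned}$$
Together with (10), this proves the claim.

**Its unique minimizer is $z$.** We have $f_z(z)=2\theta-n\in\{-1,-2\}$. If $|A(x)|\le\theta$, then $f_z(x)=s(x)\ge0$. Otherwise, since $s(x)\ge|A(x)|$,
$$f_z(x)=s(x)-2|A(x)|+2\theta\ge2\theta-n.$$
Equality requires $s(x)=|A(x)|=n$, that is, $x=z$. On the star, all values lie in $\{-2,\dots,n\}$.

**Queries do not reveal $z$.** Choose $z$ uniformly at random and fix $x$. The events $i\in A_z(x)$ are independent, each with probability at most $1/k$. If $f_z(x)\ne s(x)$, then $|A_z(x)|\ge n/2$. Markov's inequality for $(k-1)^{|A_z(x)|}$ gives
$$\Pr[f_z(x)\ne s(x)]\le(k-1)^{-n/2}\left(1+\frac{k-2}{k}\right)^n=\beta^n,\qquad\beta=\frac{2\sqrt{k-1}}k<1.$$

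Run a deterministic algorithm that makes at most $m$ queries on the function $s$, which is tree-submodular by (10). Its queries and its output form a set of at most $m+1$ points that does not depend on $z$.

If $f_z$ agrees with $s$ on this set, the algorithm gives the same output on $f_z$. That output is not $z$, because $f_z(z)\ne s(z)$. So the success probability on a random $f_z$ is at most $(m+1)\beta^n$.

Averaging over random choices gives the same bound for randomized algorithms. Hence $m\ge\frac23\beta^{-n}-1$. $\blacksquare$

## 6. L-convex functions on tropical linear spaces

Let $\omega_1,\dots,\omega_n$ be loop-free integer-valued valuated matroids of rank at most $r$, on finite sets $E_i$, given by their tables of values. Let
$$\mathcal L=\prod_i\big(\mathcal T(\omega_i)\cap\mathbb Z^{E_i}\big).$$
This is the set of integer points in the tropical linear space of their direct sum.

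By [H1, §4.3], $\mathcal L$ is a uniform semimodular lattice under the coordinatewise order, and $x\mapsto x+\mathbf 1$ is an automorphism. The interval $[x,x+\mathbf 1]$ is the product of the lattices of flats of the matroids $\mathbf M_{\omega_i+x_i}$, whose bases are the maximizers of $\omega_i+x_i$. A flat $F$ corresponds to $x_i+\mathbf 1_F$.

Following the definition for modular lattices in [H2], call $g:\mathcal L\to\mathbb Q$ *L-convex* if it is submodular and $g(x+\mathbf 1)-g(x)$ is constant. If $g$ has a minimizer, this constant is zero.

**Corollary 12.** *Suppose an L-convex function $g$ has a minimizer at $\ell_\infty$-distance $\delta$ from a given point $x^0\in\mathcal L$. Then a minimizer can be found with*
$$(\delta+1)\Big(\sum_i(|E_i|+1)^r\Big)^{O(1)}$$
*oracle calls and arithmetic operations.*

*Proof.* We use steepest descent, whose analysis follows [KS, H2]. Let $x^{t+1}$ minimize $g$ on $[x^t,x^t+\mathbf 1]$, taking $x^{t+1}=x^t$ if possible. The $i$th factor of this interval has at most $(|E_i|+1)^r$ elements, which can be listed as closures of sets of size at most $r$. So Theorem 1 computes each step.

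We show by induction that $x^t$ minimizes $g$ on $[x^0,x^0+t\mathbf 1]$. Let $z\in[x^0,x^0+(t+1)\mathbf 1]$, and put
$$z'=z\vee x^t,\qquad z''=z'\wedge(x^t+\mathbf 1).$$
By induction, $g(z\wedge x^t)\ge g(x^t)$. Submodularity gives $g(z')\le g(z)$.

By translation, $x^t+\mathbf 1$ minimizes $g$ on $[x^0+\mathbf 1,x^0+(t+1)\mathbf 1]$. This interval contains $z'\vee(x^t+\mathbf 1)$, so submodularity gives $g(z'')\le g(z')$. Since $z''\in[x^t,x^t+\mathbf 1]$, we conclude that $g(x^{t+1})\le g(z)$.

If $y$ is a minimizer at distance $\delta$, then $y+\delta\mathbf 1$ is a minimizer in $[x^0,x^0+2\delta\mathbf 1]$. Thus $x^{2\delta}$ is a global minimizer. We may stop as soon as $x^{t+1}=x^t$, because the sequence is constant from then on. $\square$

## 7. Remaining questions

Our algorithms use the ellipsoid method, and I do not know a combinatorial algorithm for Theorem 1. I also do not know whether the exponent in Theorem 2 can be made independent of $q$ for all sublattices.
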